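# A Margulis lemma for birational maps and the gap for dynamical degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in each dimension the dynamical degrees of rational self-maps of projective space, and of all rationally connected varieties, do not accumulate at 1. We also prove that on any projective variety an unbounded degree sequence grows at least linearly. We work in characteristic zero. Both results come from a higher-dimensional analogue of Lonjou's analysis of the Voronoi tessellation of the plane Cremona group.

## 1. Introduction

Let $f$ be a dominant rational self-map of a complex projective variety $X$ of dimension $n$, and let $A$ be ample. Put
$$\deg(f^k)=(f^k)^*A\cdot A^{n-1},\qquad \lambda_i(f)=\lim_k\big((f^k)^*A^i\cdot A^{n-i}\big)^{1/k}.$$

**The gap problem.** For birational maps of surfaces, $\lambda_1$ is either 1 or at least Lehmer's number $1.176\ldots$ (Diller–Favre, McMullen, Blanc–Cantat; see [BC]). The proof uses algebraically stable models. From dimension 3 on these need not exist, and $\lambda_1$ can be transcendental [BDJK]. Xie [X, "Further problems"] asks whether there is a gap above 1 in every dimension. He proves one for self-maps of $\mathbb P^n$ of degree at most $D$, with a constant depending on $D$.

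**The slow growth problem.** Cantat [C, Question 3.2] asks whether an unbounded degree sequence with $\lambda_1=1$ grows at least linearly and at most polynomially. Hu [H] recently proved the upper bound $O(k^{2n-2})$, and notes that his estimate does not give the lower bound. The lower bound is known for surfaces (Diller–Favre) and for maps that are not pseudo-regularizable [LU]. In general, Cantat and Xie [CX] showed that an unbounded degree sequence tends to infinity, and gave a lower bound of inverse Ackermann type on $\mathbb P^n$.

We prove the following. The *MRC base* of $X$ is the base of its maximal rationally connected fibration. It is a point exactly when $X$ is rationally connected.

**Theorem A.** For all $n,r$ there is $\epsilon>0$ with the following property. If $\dim X=n$ and the MRC base of $X$ has a smooth projective model of Picard number at most $r$, then
$$\lambda_i(f)\notin(1,1+\epsilon)$$
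for every dominant rational self-map $f$ of $X$ and every $i$. In particular, for $\mathbb P^n$ and all rationally connected $n$-folds there is a gap depending only on $n$.

**Theorem B.** Let $f$ be a dominant rational self-map of any complex projective variety. Either $\deg(f^k)$ is bounded, or there is $c>0$ with $\deg(f^k)\ge ck$ for all $k\geq 1$.

Both follow from a structure theorem.

**Theorem C.** For each $n$ there are $\epsilon_n>0$ and $\rho_n$ with the following property. If $f$ is a birational self-map of an $n$-fold $X$ and $\lambda_1(f)<1+\epsilon_n$, then there is an $f$-equivariant tower
$$X=X_s\dashrightarrow\cdots\dashrightarrow X_0$$
such that:

1. $X_0$ is the MRC base, and every step has rationally connected general fibres;
2. the geometric generic fibre of each step has a $\mathbb Q$-factorial projective model of Picard number at most $\rho_n$, on which $f$ and the Galois group act by semilinear isomorphisms in codimension one;
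3. $\lambda_1(f)=\lambda_1(f_0)$, where $f_0$ is the induced map of $X_0$.

For example, a Cremona transformation with $\lambda_1<1+\epsilon_n$ and no invariant fibration is conjugate to a pseudo-automorphism of a projective variety.

By the Lefschetz principle, Theorems A and B hold over every algebraically closed field of characteristic zero. In that setting Theorem B and [H] together answer Cantat's question. Theorems A and C answer Xie's question for rationally connected varieties, and reduce the general case to non-uniruled varieties. For those we do not obtain a gap independent of the Picard number.

**The method.** Lonjou [L] studies the tiling of a convex set of Picard–Manin classes by the nearest model of the plane. Its cells crowd together only at explicit cusps, which come from pencils of lines or from nine points. Cells with no common cusp are separated by a universal distance [L, §3.3.2].

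We follow this scheme in dimension $n$. The cell of a polarization $H$ is the minimal model of $K+H$, and the cusps are fibrations. Away from the cusps, only boundedly many cells are met as $H$ increases within a neighbourhood of universal size. This gives a Margulis lemma (Theorem 5.2). It applies to maps with $\lambda_1$ close to 1, because they almost fix a polarization.

## 2. Conventions and quoted results

Let $K$ be a field isomorphic to $\mathbb C$, such as the algebraic closure of a complex function field. Let $F/K$ be finitely generated of transcendence degree $n\ge1$. A *model* is a normal projective $K$-variety $X$ with function field $F$. We regard its set $\operatorname{Div}(X)$ of prime divisors as a set of valuations of $F$.

The map $X\dashrightarrow V$ is a *birational contraction* if $\operatorname{Div}(V)\subset\operatorname{Div}(X)$. We then write $D_V$ for the pushforward of a divisor $D$. If both models are $\mathbb Q$-factorial, comparison with a common resolution gives
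$$\rho(X)-\rho(V)=\#\big(\operatorname{Div}(X)\setminus \operatorname{Div}(V)\big).\tag{1}$$

Divisors have rational coefficients unless stated otherwise, and "psef" means pseudoeffective. Log discrepancies are written $a(P,X,B)$. A pair is $\varepsilon$-lc if they are all at least $\varepsilon$. We use the following results.

**(M) Minimal models [BCHM].** Let $(X,B)$ be a $\mathbb Q$-factorial projective klt pair with big real boundary, over a projective base. There is an MMP that ends with a relatively semiample $K+B$ if $K_X+B$ is relatively psef, and with a Mori fibre space otherwise. Log discrepancies do not decrease along it. For any klt pair, any set of exceptional divisors of log discrepancy at most 1 is finite, and is the set of exceptional divisors of a $\mathbb Q$-factorial modification.

**(F) Fano type fibrations [B2, Theorems 1.2–1.4].** An *$(n,r,\varepsilon)$-fibration* consists of a projective $\varepsilon$-lc pair $(V,\Gamma)$ of dimension $n$, a contraction $g:V\to Z$, and a very ample $A_Z$ with $A_Z^{\dim Z}\le r$. One requires that $-K_V$ is big over $Z$ and that $K_V+\Gamma\sim_{\mathbb Q}g^*L$ with $A_Z-L$ ample. The map $g$ may be birational or constant. There are $R=R(n,r,\varepsilon)$ and $t=t(n,r,\varepsilon)>0$ such that:

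- **(F1)** The varieties $V$ form a bounded family. Each has a very ample $A$ with $A^n\le R$ and $A-g^*A_Z$ nef.
- **(F2)** If $D\ge0$ is $\mathbb Q$-Cartier and $g^*A_Z+\Gamma-D$ is psef, then $(V,\Gamma+tD)$ is klt.

To obtain $A$ in (F1), apply the log boundedness theorem of [B2] to $(V,\Gamma+\frac12G)$, with $G\in|g^*A_Z|$ general. This gives a very ample $A_0$ with $A_0^n$ and $G\cdot A_0^{n-1}$ bounded. Take $A=A_0+G$. The case where $Z$ is a point includes the boundedness of $\varepsilon$-lc Fano varieties [B1].

**(S) Singularities of the base.** Let $(W,B)$ be a projective klt pair of dimension $n$, and let $h:W\to Y$ be a contraction with $K_W+B\sim_{\mathbb Q}h^*L$. For a divisor $Q$ over $Y$ put
$$b(Q)=\min\{a(P,W,B)/m:\ \operatorname{ord}_P|_{K(Y)}=m\operatorname{ord}_Q,\ m\geq1\}.$$
On a sufficiently high resolution $\mu:\tilde Y\to Y$, the canonical bundle formula of Kawamata and Ambro [A] gives $\mu^*L\sim_{\mathbb Q}K_{\tilde Y}+\tilde B+M$. Here $M$ is nef, $\mu_*\tilde B\ge0$, and $a(Q,\tilde Y,\tilde B)=b(Q)$ for all $Q$. If $(W,B)$ is $\varepsilon$-lc and $B$ is big, then $b$ has a positive lower bound depending only on $n,\varepsilon$ [B3, Theorem 1.1].

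Given a very ample $A$ on a model $V$, write $\deg D=D\cdot A^{n-1}$. Adjunction on a general curve section gives
$$\deg(-K_V)\le (n+1)A^n.\tag{2}$$

**Lemma 2.1.** If $D$ is $\mathbb Q$-Cartier and psef, then $(\deg D)A-D$ is nef.

*Proof.* By perturbing and scaling, assume that $D$ is an effective Cartier divisor. Let $C$ be a curve with $D\cdot C>0$. Let $\pi:V\to\mathbb P^n$ be a general finite linear projection.

The triples $(x,y,z)$ with $x\in C$, $y\in \operatorname{Supp}D\setminus\{x\}$ and $z$ on the line $xy$ form a set of dimension at most $n+1$. The centre of $\pi$ has codimension $n+1$. So only finitely many such pairs $(x,y)$ satisfy $\pi(x)=\pi(y)$. Hence no component of $\pi^{-1}(\pi(C))$ other than $C$ lies in $\operatorname{Supp}D$.

The cycle $\pi^*[\pi(C)]$ is effective and contains $C$. Therefore
$$D\cdot C\le D\cdot\pi^*[\pi(C)]=\pi_*D\cdot[\pi(C)]\le(\deg D)(A\cdot C).\qquad\square$$

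**The divisor of a subfield.** Let $K\subsetneq E\subset F$, and let $t_1,\dots,t_p$ be a transcendence basis of $E/K$. Let $K_{X,E}$ be the divisor of $dt_1\wedge\dots\wedge dt_p$, viewed as a rational section of $\Omega^p$ on the smooth locus of $X$.

Its class does not depend on the basis, and $K_{X,F}=K_X$. It is compatible with pushforward under birational contractions. For a birational morphism $q:W'\to W$ of smooth models, $K_{W',E}\ge q^*K_{W,E}$.

## 3. A cusp or a bounded model

The induction along a tower of fibrations in this section is modelled on the boundedness arguments of Birkar–Di Cerbo–Svaldi [BDS] and Birkar [B3].

**Proposition 3.1.** Let $n\ge1$ and let $\varepsilon\in(0,1]$ be rational. There is $r=r(n,\varepsilon)$ such that for every $\kappa\in(0,1)$ there is an integer $T=T(n,\varepsilon,\kappa)\geq1$ with the following property. Let $(X,B)$ be a $\mathbb Q$-factorial projective $\varepsilon$-lc pair of dimension $n$, with $B$ and $K_X+B$ big. Then at least one of the following holds.

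- **(Cusp)** There is a subfield $K\subsetneq E\subset F$ such that $K_{X,E}+T(K_X+B)$ is psef.
- **(Bounded)** There are a birational contraction $X\dashrightarrow V$ to a $\mathbb Q$-factorial model and a very ample $A$ on $V$ such that $A^n\le r$, the pair $(V,B_V)$ is $\varepsilon/8$-lc, and $\deg(K_V+B_V)\le\kappa$.

It matters that $r$ does not depend on $\kappa$.

*Proof.* We use induction on $n$. Choose positive rational constants in the following order, with $d$ ranging over $1,\dots,n-1$.

- Choose $\varepsilon_1\le1$ such that $b\ge2\varepsilon_1$ in (S) for $\varepsilon/2$-lc pairs of dimension $n$.
- Choose an integer $r_1\geq1$ with $r_1\ge r(d,\varepsilon_1)$, and choose $t_1\le t(d,r_1,\varepsilon_1/8)$.
- Put $r=R(n,r_1,\varepsilon/4)$ and choose $t\le t(n,r_1,\varepsilon/4)$.
- Choose $\kappa_1\le\min\{t_1,\ \varepsilon/(4r),\ \kappa/(2r)\}$.
- Choose an integer $T\ge\max\{T(d,\varepsilon_1,\kappa_1),\ 2/t,\ 2(n+2)r/\kappa\}$.

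Assume that (Cusp) fails.

**Step 1: a fibration.** Taking $E=F$ shows that $K_X+\frac T{T+1}B$ is not psef. So the least $\theta$ for which $K_X+\theta B$ is psef satisfies
$$0<(1-\theta)/\theta<1/T.$$
By (M), $(X,\theta B)$ has a good minimal model $X'$. Its ample model $X'\to Z$ has $\dim Z<n$. Intersecting with a general curve in a fibre shows that $\theta$ is rational.

Choose a resolution $Y_0\to Z$ such that every prime divisor of $X$ dominates either $Y_0$ or a prime divisor of $Y_0$. This is possible because only finitely many prime divisors of $X$ fail this condition for $Z$, and their valuations restrict to divisorial valuations of $K(Z)$.

Let $p:W\to X$ be a log resolution of $(X,B)$ that maps to $X'$ and to $Y_0$. Let $B_W$ be the strict transform of $\theta B$ plus $1-\varepsilon/2$ times the reduced exceptional divisor. Then $(W,B_W)$ is $\varepsilon/2$-lc, $B_W$ is big, and
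$$K_W+B_W=p^*(K_X+\theta B)+N.\tag{3}$$
Here $N$ is exceptional, and every $p$-exceptional divisor has coefficient at least $\varepsilon/2$ in $N$.

The divisor (3) is the pullback of $K_{X'}+\theta B_{X'}$ plus an effective divisor exceptional over $X'$. So it has Kodaira dimension zero on the generic fibre over $Y_0$. An MMP over $Y_0$ therefore gives an $\varepsilon/2$-lc pair $(W',B')$ and a contraction $h:W'\to Y'$, with $Y'\to Y_0$ birational, such that
$$K_{W'}+B'\sim_{\mathbb Q}h^*L$$
for a psef divisor $L$.

If $Z$ is a point, put $(V,\Gamma_V)=(W',B')$, let $V_1$ be a point, put $L_1=A_1=0$, and go to Step 5.

**Step 2: a pair on the base.** Let $\psi:X\dashrightarrow Y'$ be the induced map. Choose an ample $G$ on $Y'$ so small that $(1-\theta)B-\psi^*G$ is psef. By (3) and the MMP, $K_X+\theta B-\psi^*L$ is psef. Hence
$$K_X+B-\psi^*(L+G)\ \text{ is psef}.\tag{4}$$

Apply (S) to $h$. Since $M+\mu^*G$ is nef and big, there is an effective $J\sim_{\mathbb Q}M+\mu^*G$ such that $(\tilde Y,\tilde B+2J)$ has nonnegative log discrepancies. Push $\tilde B+J$ down to $Y'$, and pass to a small $\mathbb Q$-factorialization $Y\to Y'$. We keep the names $L,G,\psi$ on $Y$. We obtain a pair $(Y,\Delta)$ with $\Delta$ big and
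$$K_Y+\Delta\sim_{\mathbb Q}L+G,\qquad \varepsilon_1\le b(Q)/2\le a(Q,Y,\Delta)\le b(Q)\quad\text{for all }Q.$$
In particular $K_Y+\Delta$ is big, so the induction hypothesis applies.

No prime divisor of $X$ maps into a subset of codimension at least two in $Y$. Pulling back forms therefore gives $K_{X,E}\ge\psi^*K_{Y,E}$ for $E\subset K(Y)$. By (4), (Cusp) for $(Y,\Delta)$ would imply (Cusp) for $(X,B)$.

So there are a birational contraction $Y\dashrightarrow V_1$ to a $\mathbb Q$-factorial model and a very ample $A_1$ of volume at most $r_1$ such that $(V_1,\Delta_1)$ is $\varepsilon_1/8$-lc and $\deg(K_{V_1}+\Delta_1)\le\kappa_1$. For a divisor on $Y$, the subscript 1 denotes its pushforward to $V_1$. By Lemma 2.1,
$$\kappa_1A_1-(K_{V_1}+\Delta_1)\quad\text{and}\quad\kappa_1A_1-L_1\quad\text{are nef}.\tag{5}$$

**Step 3: the contraction of the base is almost crepant.** For a divisor $D$ on $Y$ and a divisor $Q$ over $Y$, put
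$$e_Q(D)=\operatorname{ord}_Q(D_1)-\operatorname{ord}_Q(D).$$
This is linear in $D$, depends only on the $\mathbb Q$-linear equivalence class, and vanishes for $Q\in\operatorname{Div}(V_1)$. It is nonnegative when $D$ is semiample. Moreover
$$e_Q(K_Y+\Delta)=a(Q,Y,\Delta)-a(Q,V_1,\Delta_1).$$

Choose an effective $D\sim_{\mathbb Q}K_Y+\Delta$. By (5), we may apply (F2) to the identity map of $(V_1,\Delta_1)$ and the divisor $D_1/\kappa_1$. Since $\kappa_1\le t_1$, the pair $(V_1,\Delta_1+D_1)$ is klt. Thus
$$e_Q(D)\le\operatorname{ord}_Q(D_1)\le a(Q,V_1,\Delta_1)=a(Q,Y,\Delta)-e_Q(D).$$
As $e_Q(G)\ge0$, we conclude that
$$e_Q(L)\le e_Q(D)\le b(Q)/2.\tag{6}$$

**Step 4: lifting to the total space.** Take a high resolution $u:U\to W'$ with a morphism $g:U\to V_1$. Define $\Gamma$ by
$$K_U+\Gamma=u^*(K_{W'}+B'-h^*L)+g^*L_1\sim_{\mathbb Q}g^*L_1.$$
If $\operatorname{ord}_P$ is trivial on $K(Y)$, then $a(P,U,\Gamma)=a(P,W',B')$. If it restricts to $m\operatorname{ord}_Q$, then (6) and the definition of $b$ give
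$$a(P,U,\Gamma)=a(P,W',B')-m\,e_Q(L)\ge\tfrac12a(P,W',B').$$
So all log discrepancies of $(U,\Gamma)$ are at least $\varepsilon/4$.

Call a prime divisor of $U$ *bad* if it is $u$-exceptional or if its image in $V_1$ has codimension at least two. There are finitely many bad divisors. Along all other divisors, $\Gamma$ agrees with $B'$. We may assume that the bad divisors and the strict transform of $B'$ have simple normal crossings.

Raise every bad coefficient of $\Gamma$ to a rational number in $(1-\varepsilon/4,1)$. This gives a big klt boundary $\Gamma+\Xi$, where $\Xi\ge0$ is supported exactly on the bad divisors. Over $V_1$ we have $K_U+\Gamma+\Xi\sim_{\mathbb Q}\Xi$.

We claim that $g_*\mathcal O_U(j\Xi)=\mathcal O_{V_1}$ for divisible $j>0$. A local section has no poles on the generic fibre of $h$, so it lies in $K(Y)$. Each prime divisor $Q$ of $V_1$ is a prime divisor of $Y'$. It is therefore dominated by a prime divisor of $W'$, and that divisor is not bad. So the section has no pole along $Q$. This proves the claim.

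Run a $(K_U+\Gamma+\Xi)$-MMP over $V_1$, ending with $g:V\to V_1$. The divisor $\Xi_V$ is semiample over $V_1$, and its multiples have the same direct images as those of $\Xi$. By the claim, $\Xi_V=0$.

Thus $W'\dashrightarrow V$ is a birational contraction, $\Gamma_V$ is the pushforward of $B'$, and $K_V+\Gamma_V\sim_{\mathbb Q}g^*L_1$. The pair $(V,\Gamma_V)$ is crepant to $(U,\Gamma)$, so it is $\varepsilon/4$-lc.

**Step 5: conclusion.** By (5) and the bigness of $\Gamma_V$, the map $(V,\Gamma_V)\to V_1$ is an $(n,r_1,\varepsilon/4)$-fibration. Take $A$ from (F1), so that $A^n\le r$. Then
$$\deg(K_V+\Gamma_V)\le\kappa_1r<\varepsilon/2.$$
Push (3) forward to $V$. Since $K_X+\theta B$ is psef, a surviving component of $N$ would make this degree at least $\varepsilon/2$. So no component survives. Hence $X\dashrightarrow V$ is a birational contraction and $\Gamma_V=\theta B_V$.

By (F2), $(V,(1+t)\Gamma_V)$ is klt. Since $B_V\le(1+t/2)\Gamma_V$, the pair $(V,B_V)$ is $\varepsilon/8$-lc. Finally, (2) gives $\deg\Gamma_V\le(n+2)r$, and so
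$$\deg(K_V+B_V)\le\kappa_1r+(n+2)r/T\le\kappa.\qquad\square$$

## 4. All nearby cusps lie in one proper subfield

**Lemma 4.1.** Let $\Phi$ be a klt Fano variety. Let $D$ be an integral $\mathbb Q$-Cartier divisor that is ample or numerically trivial. Then there is no nonzero map $\mathcal O_\Phi(D)\to\Omega_\Phi^{[j]}$ with $j\ge1$.

*Proof.* Suppose there is such a map. The Bogomolov–Sommese theorem [GKKP, Theorem 7.2] says that $D$ has Iitaka dimension at most $j$. If $D$ is ample, this forces $j=\dim\Phi$. Then $K_\Phi$ is big, which is absurd.

If $D\equiv0$, then $D$ is torsion by the basepoint-free theorem. Its cyclic cover is étale in codimension one, so it is a klt Fano variety with a nonzero reflexive $j$-form. But klt Fano varieties are rationally connected [Z], and rationally connected klt varieties have no such forms [GKKP, Theorem 5.1]. $\square$

**Lemma 4.2.** For all $n,T$ there is a rational $\eta\in(0,\frac12]$ with the following property. Let $H$ be big and semiample on a smooth model $W$, and suppose that $K_W+(1-\eta)H$ is not psef. Then there is a model with a Mori fibre space structure $X'\to Z$ such that $K(Z)$ contains every subfield $E$ for which $K_{W,E}+T(K_W+H)$ is psef.

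*Proof.* Represent $(1-\eta)H$ by a $\frac12$-lc boundary, and run an MMP to a Mori fibre space $\pi:X'\to Z$. Since $\rho(X'/Z)=1$, every psef divisor on $X'$ is $\pi$-nef. In particular $-K_{X'}$ is $\pi$-ample, and a general fibre $\Phi$ is a $\frac12$-lc Fano variety.

By boundedness and (2), $\Phi$ contains a complete intersection curve $C$ that lies in the smooth locus of $X'$ and satisfies $-K_{X'}\cdot C\le c$. Here $c$ depends only on $n$. Choose $\eta$ with $2\eta cT<1$.

From $(1-\eta)H_{X'}\cdot C<-K_{X'}\cdot C$ we get $(K_{X'}+H_{X'})\cdot C<2\eta c$. For $E$ as in the statement, it follows that $K_{X',E}\cdot C>-1$. This number is an integer, so it is nonnegative. Hence $K_{X',E}|_\Phi$ is ample or numerically trivial.

Suppose that $E\not\subset K(Z)$. Where $\pi$ is smooth over the smooth locus of $Z$, the bundle $\Omega^p_{X'}$ has a filtration with quotients $\pi^*\Omega_Z^{p-j}\otimes\Omega^j_{X'/Z}$. The field $K(Z)$ is algebraically closed in $F$, so the form $dt_1\wedge\dots\wedge dt_p$ does not lie in $\pi^*\Omega^p_Z$.

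The line bundle $\mathcal O(K_{X',E})$ therefore maps nontrivially to a quotient with $j\ge1$. On a general fibre this gives a nonzero map $\mathcal O_\Phi(K_{X',E}|_\Phi)\to\Omega^{[j]}_\Phi$, contradicting Lemma 4.1. $\square$

## 5. The Margulis lemma

A *polarization* of $F/K$ is the $\mathbb Q$-linear equivalence class of a big semiample divisor on some model, identified with its pullbacks. On a common model, write

- $H\preceq H'$ if $H'-H$ is semiample;
- $H\le H'$ if $H'-H$ is psef.

Let $\operatorname{Aut}(F;K)$ be the group of field automorphisms $\varphi$ of $F$ with $\varphi K=K$. It acts on models, valuations and polarizations. It preserves canonical classes, intersection numbers, Picard numbers and both orders.

Suppose $K_W+H$ is big on a smooth model $W$ carrying $H$. Let $\mathcal D(H)$ be the set of prime divisors of $W$ not contained in the stable base locus of $K_W+H$. This set does not depend on $W$, because on a higher model every exceptional divisor is a fixed component. We have
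$$H\preceq H'\ \Rightarrow\ \mathcal D(H)\subset\mathcal D(H'),\qquad\mathcal D(\varphi H)=\varphi\mathcal D(H).$$
By (M), $\mathcal D(H)=\operatorname{Div}(X_H)$ for a $\mathbb Q$-factorial minimal model $X_H$ of $K_W+H$.

The non-uniruled case is known; compare the quasi-minimal models of [PS].

**Lemma 5.1.** If a smooth model $W$ is not uniruled, there is a $\mathbb Q$-factorial model $X$ with $\rho(X)\le\rho(W)$ such that $\operatorname{Aut}(F;K)$ preserves $\operatorname{Div}(X)$.

*Proof.* By [BDPP], $K_W$ is psef. Consider the prime divisors $P$ whose Nakayama multiplicity $\sigma_P(K_W)$ vanishes. This set is independent of the smooth model, and it omits only finitely many prime divisors of $W$ [N, Chapter III]. For $A$ ample, $\sigma_P(K_W+sA)$ increases to $\sigma_P(K_W)$ as $s\downarrow0$. So the set equals $\mathcal D(sA)$ for small rational $s>0$. Take $X=X_{sA}$. $\square$

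Call an extension $F/E$ *RC* if $E$ is algebraically closed in $F$ and the geometric generic fibre is rationally connected.

**Theorem 5.2 (Margulis lemma).** For each $n$ there are $\delta>0$ and integers $m,\rho$ with the following property. Let $F/K$ be uniruled of dimension $n$. Let $H_0\preceq\dots\preceq H_m$ be polarizations with $H_m\le(1+\delta)H_0$, and put
$$S=\{\varphi\in\operatorname{Aut}(F;K):\ \varphi H_i\preceq H_{i+1}\text{ for }0\le i<m\}.$$
Then at least one of the following holds.

- **(a)** There is a field $K\subsetneq E\subsetneq F$ such that $F/E$ is RC and $\varphi E=E$ for all $\varphi\in S$.
- **(b)** There is a $\mathbb Q$-factorial model $X$ with $\rho(X)\le\rho$ and $\varphi\operatorname{Div}(X)=\operatorname{Div}(X)$ for all $\varphi\in S$.

*Proof.* Put $r=r(n,\frac12)$, $T=T(n,\frac12,\frac12)$ and $t=t(n,r,\frac1{16})$. Take $\eta$ from Lemma 4.2. Choose a rational $\delta>0$ with
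$$2\delta\le\eta,\qquad 2\delta\le t,\qquad \delta(n+2)r<\tfrac12.$$
By (F1), total spaces of $(n,r,\frac1{32})$-fibrations have Picard number at most some $\rho$. Put $m=\max(n,\rho)$.

Let $W$ be a smooth model carrying all the $H_i$. Since $K_W$ is not psef, we can rescale all the $H_i$ by one rational number so that $K_W+H_0$ is big and $K_W+(1-\delta)H_0$ is not psef. Then $K_W+(1-\eta)H_m$ is not psef.

For a polarization $H$, consider all subfields $E$ such that $K_{W',E}+T(K_{W'}+H)$ is psef on a smooth model $W'$ carrying $H$. This condition does not depend on $W'$. Let $E(H)$ be the algebraic closure in $F$ of the field they generate over $K$. Then $E(H)$ increases with $H$, and $E(\varphi H)=\varphi E(H)$. By Lemma 4.2, $E(H_m)\subset K(Z)$ for the base $Z$ of a Mori fibre space.

**Case 1: $E(H_0)\ne K$.** The fields $E(H_i)$ are nested and algebraically closed in $F$, and their transcendence degrees lie in $[1,n-1]$. So $E(H_i)=E(H_{i+1})=:E'$ for some $i$. For $\varphi\in S$ we get $\varphi E'\subset E'$. Equality follows by comparing transcendence degrees.

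Since $E'\subset K(Z)$, the geometric generic fibre of $F/E'$ is uniruled. Let $E$ be the function field of the base of the relative MRC fibration of $F/E'$ [K, IV.5]. Then $E'\subset E\subsetneq F$. The field $E$ is canonically determined by $E'$, so it satisfies (a).

**Case 2: $E(H_0)=K$.** Choose $B\sim_{\mathbb Q}H_0$ with $(W,B)$ $\frac12$-lc. Proposition 3.1 gives a birational contraction $W\dashrightarrow V$ and a very ample $A$ such that $A^n\le r$, the pair $(V,B_V)$ is $\frac1{16}$-lc, and $\deg(K_V+B_V)\le\frac12$. By Lemma 2.1, the identity map of $(V,B_V)$ is an $(n,r,\frac1{16})$-fibration.

Choose an effective $D\sim_{\mathbb Q}H_m-H_0$ on $W$, and put $\Theta=B_V+D_V$. Since $B_V-D_V/\delta$ is psef, (F2) shows that $(V,B_V+2D_V)$ is klt. So $(V,\Theta)$ is $\frac1{32}$-lc. By (2),
$$\deg(K_V+\Theta)\le\tfrac12+\delta(n+2)r<1,$$
so $A-(K_V+\Theta)$ is ample by Lemma 2.1.

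Let $V^+\to V$ be a $\mathbb Q$-factorial model extracting exactly the exceptional divisors with $a(P,V,\Theta)\le1$. With the crepant boundary it is an $(n,r,\frac1{32})$-fibration. Hence $\rho(V^+)\le\rho$.

We claim that $\mathcal D(H_m)\subset\operatorname{Div}(V^+)$. On a common resolution $q:W'\to V$ of $W$ and $V$, write
$$K_{W'}+H_m\sim_{\mathbb Q}q^*(K_V+\Theta)+R^+-R^-,$$
where $R^\pm$ are effective and $q$-exceptional with no common component. An exceptional divisor $P$ has coefficient at least $a(P,V,\Theta)-1$ in $R^+-R^-$. So every prime divisor of $W'$ outside $\operatorname{Div}(V^+)$ is a component of $R^+$. Since $R^+$ is exceptional, its components lie in the stable base locus. This proves the claim.

We now have
$$\mathcal D(H_0)\subset\dots\subset\mathcal D(H_m)\subset\operatorname{Div}(V^+).$$
By (1), at most $\rho-1$ of these inclusions are strict. Choose $i$ with $\mathcal D(H_i)=\mathcal D(H_{i+1})$, and put $X=X_{H_i}$. For $\varphi\in S$,
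$$\operatorname{Div}(\varphi X)=\mathcal D(\varphi H_i)\subset\mathcal D(H_{i+1})=\operatorname{Div}(X).$$
Since $\rho(\varphi X)=\rho(X)$, (1) gives equality. This is (b). $\square$

## 6. Proofs of Theorems C and A

For $\varphi\in\operatorname{Aut}(F;K)$ and a polarization $A$, put $\deg(\varphi^k)=\varphi^kA\cdot A^{n-1}$. Changing $A$ changes this sequence by a bounded factor.

**Lemma 6.1.** Suppose $\varphi$ preserves $\operatorname{Div}(X)$, where $X$ is $\mathbb Q$-factorial. Then $\varphi$ acts on integral Weil divisors modulo numerical equivalence by a matrix $M\in \mathrm{GL}_{\rho(X)}(\mathbb Z)$, and $\deg(\varphi^k)\asymp\|M^k\|$.

*Proof.* The models $X$ and $\varphi X$ have the same prime divisors. For a common resolution $W$, both of their spaces $N^1$ equal $N^1(W)$ modulo the exceptional divisors. So $M$ is defined, and it preserves the psef cone.

For $A$ ample on $X$, the projection formula gives $\deg(\varphi^k)=M^kA\cdot A^{n-1}$. This is comparable to $\|M^k\|$, because $A$ is interior to the psef cone and $A^{n-1}$ is positive on its nonzero elements. $\square$

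For fixed $\rho$, only finitely many monic integer polynomials of degree at most $\rho$ have all their roots in the disc $|z|\le2$. So the spectral radii of integer matrices of size at most $\rho$ do not accumulate at 1.

*Proof of Theorem C.* Let $\delta(d),m(d),\rho(d)$ be the constants of Theorem 5.2, and put $\rho_n=\max_{d\le n}\rho(d)$. Choose $\epsilon_n>0$ such that:

- $(1+\epsilon_n)^{m(d)}<1+\delta(d)$ for all $d\le n$;
- no integer matrix of size at most $\rho_n$ has spectral radius in $(1,1+\epsilon_n)$.

Let $\varphi=f^*$, and let $E_0$ be the function field of the MRC base. Choose a chain
$$E_0\subsetneq E_1\subsetneq\dots\subsetneq E_s=\mathbb C(X)$$
of $\varphi$-invariant fields, with each step RC, of maximal length. Let $f_j$ be the map induced on $E_j$. Let $\ell_j$ be the first relative dynamical degree of $f_j$ over $f_{j-1}$, that is, the growth rate of degrees on the generic fibre. The product formula [DN] says that
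$$\lambda_1(f_j)=\max\{\lambda_1(f_{j-1}),\ell_j\}.\tag{7}$$
In particular $\ell_j<1+\epsilon_n$.

Fix $j$. Put $K=\overline{E_{j-1}}$ and $F=E_j\otimes_{E_{j-1}}K$, and let $d$ be the dimension of $F/K$. Write $m=m(d)$ and $\delta=\delta(d)$. Extend $\varphi$ to an element of $\operatorname{Aut}(F;K)$. Let $A$ be a polarization defined over $E_{j-1}$. All the $\varphi^kA$ are then fixed by $\operatorname{Gal}(K/E_{j-1})$.

Choose a rational $\mu\in(\ell_j,1+\epsilon_n)$. For a large integer $N$, put
$$H_i=\sum_{k=0}^{N+i}\mu^{\,i-k}\varphi^kA\qquad(0\le i\le m).$$
Then
$$H_{i+1}=\mu H_i+\mu^{-N}\varphi^{N+i+1}A=\mu^{i+1}A+\varphi H_i.$$
So $H_i\preceq H_{i+1}$ and $\varphi H_i\preceq H_{i+1}$. Siu's inequality gives
$$\varphi^kA\le \frac{d\deg(\varphi^k)}{A^d}\,A.$$
Also $A\le H_0$ and $\mu^{-k}\deg(\varphi^k)\to0$. Since $\mu^m<1+\delta$, for large $N$ we have
$$H_m=\mu^m\Big(H_0+\sum_{k=N+1}^{N+m}\mu^{-k}\varphi^kA\Big)\le(1+\delta)H_0.$$
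So Theorem 5.2 applies, and $S$ contains both $\varphi$ and the Galois group.

Suppose (a) holds. By Galois descent, the field it provides is $E\otimes_{E_{j-1}}K$ for a $\varphi$-invariant field $E_{j-1}\subsetneq E\subsetneq E_j$, and $E_j/E$ is RC. The extension $E/E_{j-1}$ is also RC, since images of rationally connected varieties are rationally connected. This contradicts maximality.

So (b) holds, which is assertion 2. By Lemma 6.1, $\ell_j$ is the spectral radius of an invertible integer matrix of size at most $\rho_n$. Hence $\ell_j=1$, and (7) gives assertion 3. $\square$

*Proof of Theorem A.* Choose $0<\epsilon'\le\epsilon_n$ such that $(1+\epsilon')^n<2$ and no integer matrix of size at most $r$ has spectral radius in $(1,1+\epsilon')$. Recall that the sequence $\lambda_i(f)\ge1$ is log-concave, that $\lambda_0=1$, and that $\lambda_n$ is the topological degree.

Suppose $\lambda_1(f)<1+\epsilon'$. Then $\lambda_n\le\lambda_1^n<2$, so $f$ is birational. By Theorem C, $\lambda_1(f)=\lambda_1(f_0)$. The MRC base is a point or is not uniruled [GHS]. Lemmas 5.1 and 6.1 therefore give $\lambda_1(f_0)=1$. Hence all $\lambda_i(f)$ equal 1.

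Otherwise, log-concavity gives $\lambda_i(f)\ge(1+\epsilon')^{1/n}$ for $1\le i\le n-1$, while $\lambda_0$ and $\lambda_n$ are integers. Take $1+\epsilon=(1+\epsilon')^{1/n}$. $\square$

## 7. Proof of Theorem B

Assume that $\liminf\deg(f^k)/k=0$. We must show that the degrees are bounded.

We have $\lambda_1(f)=1$, so $f$ is birational. Degrees are submultiplicative up to a constant, and a change of model alters them by a bounded factor (see [CX, §1]). So we may change models and replace $f$ by an iterate. The degrees of a factor of $f$, and the relative degrees, are $O(\deg f^k)$. They therefore satisfy the same assumption.

An element $M\in\mathrm{GL}_\rho(\mathbb Z)$ with $\liminf\|M^k\|/k=0$ has finite order, by Kronecker's theorem and the Jordan form. By Lemmas 5.1 and 6.1, $f_0$ has bounded degrees.

We now go up the tower of Theorem C. It suffices to treat one step $\pi:X\dashrightarrow Y$, assuming that the induced map $g$ of $Y$ has bounded degrees. By Weil's regularization theorem (see [CX, §3]), after passing to an iterate we may assume that $Y$ is smooth and projective and that $g\in\operatorname{Aut}^0(Y)$. Fix an ample $A_Y$. Then $g$ preserves the degree of each prime divisor of $Y$. Put $E=\mathbb C(Y)$ and $\varphi=f^*$.

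**Step 1: linearization over $Y$.** Let $V$ be the model of the geometric generic fibre given by Theorem C. The matrix of Lemma 6.1 has finite order, so we may assume it is the identity. If $Y$ is a point we are done, so assume $\dim Y\geq1$.

Take an effective very ample divisor on a model of $\mathbb C(X)/E$, and let $D$ be its total transform on $V$. Both $D$ and $\varphi D$ are Galois invariant, and $\varphi D\equiv D$. Since $V$ is rationally connected, after replacing $D$ by a multiple we have $\varphi D=D+\operatorname{div}(s)$. By Hilbert's Theorem 90 we may take $s\in\mathbb C(X)$.

The space
$$R=\{u\in\mathbb C(X):\operatorname{div}(u)+D\ge0\}\cup\{0\}$$
is finite-dimensional over $E$, contains 1, and generates $\mathbb C(X)$ over $E$. The map $\Psi(u)=s\,\varphi(u)$ is a semilinear automorphism of $R$.

A basis of $R$ maps $X$ birationally onto a subvariety of $Y\times\mathbb P^N$ whose generic fibre is linearly nondegenerate. If $a\in\mathrm{GL}_{N+1}(E)$ is the matrix of $\Psi$, then
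$$f^k(y,z)=(g^ky,\ a_k(y)z),\qquad a_k=(a\circ g^{k-1})\cdots(a\circ g)\,a.$$
Replace $X$ by a resolution of this subvariety.

**Step 2: degrees and heights.** For a nonzero matrix or vector $b$ over $E$ and a prime divisor $Q\subset Y$, let $\operatorname{ord}_Q(b)$ be the least order of an entry. Let
$$h(b)=-\sum_Q\deg(Q)\operatorname{ord}_Q(b)$$
be the usual projective height, extended to $\overline E$ in the standard way. We claim that
$$\deg(f^k)\asymp1+h(a_k).\tag{8}$$
We use the fact that any linear form on $N^1$ is bounded on effective classes by a constant times the degree.

The divisor $D_k=-\sum_Q\operatorname{ord}_Q(a_k)Q$ is linearly equivalent to an effective divisor and has degree $h(a_k)$. The formula for $f^k$ shows that $\mathcal O(1)+\pi^*D_k-(f^k)^*\mathcal O(1)$ is an effective class. As $g^*A_Y\equiv A_Y$, this gives the upper bound in (8).

For the lower bound, choose $N+2$ geometric points $x_j$ of the generic fibre whose images in $\mathbb P^N$ are in general linear position. Let $Y_j\subset X$ be their closures. The linear system defining $a_kz$ has no base point on the generic fibre. Restricting it to $Y_j$ gives
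$$h(a_kx_j)\le (f^k)^*\mathcal O(1)\cdot Y_j\cdot\pi^*A_Y^{\dim Y-1}\le C\deg(f^k).$$
By Cramer's rule, the entries of $a_k$ are, up to a common factor, fixed multihomogeneous polynomials in the coordinates of the points $a_kx_j$. So $h(a_k)\le C'\deg(f^k)$. This proves (8).

**Step 3: the height is bounded or at least linear.** For $b\in\mathrm{GL}_{N+1}(E)$ put
$$\tau_Q(b)=\frac{\operatorname{ord}_Q(\det b)}{N+1}-\operatorname{ord}_Q(b)\ge0.$$
Principal divisors have degree zero, so $h(b)=\sum_Q\deg(Q)\tau_Q(b)$.

The function $\tau_Q$ is subadditive. It vanishes exactly on the group $E^*\mathrm{GL}_{N+1}(\mathcal O_{Y,Q})$, and it is invariant under left and right multiplication by this group. Also $\tau_Q(b\circ g)=\tau_{gQ}(b)$.

Only finitely many $Q$ have $\tau_Q(a)\ne0$, and only their $g$-orbits contribute to $h(a_k)$. After passing to an iterate, each of these orbits is a single divisor or is infinite. It suffices to show that the contribution of each orbit is bounded or grows linearly.

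*A fixed divisor $Q$.* The map $\Psi$ permutes the $\mathcal O_{Y,Q}$-lattices in $R$. So it acts by a simplicial isometry on the Bruhat–Tits building of their homothety classes. Let $o$ be the class of the standard lattice. By the theory of elementary divisors, $\tau_Q(a_k)\asymp\operatorname{dist}(o,\Psi^ko)$.

The building is a complete CAT(0) complex with finitely many shapes of cells, so a simplicial isometry has a fixed point or an axis [Br]. Hence $\tau_Q(a_k)$ is bounded or grows linearly.

*An infinite orbit $Q_i=g^iQ_0$.* Index it so that $\tau_{Q_i}(a)=0$ for $i\notin[0,w]$, and let $k>w$. There are $k-w$ indices $i$ for which $[i,i+k-1]$ contains $[0,w]$. For each of them, the invariance of $\tau$ gives $\tau_{Q_i}(a_k)=\tau_{Q_0}(a_{w+1})$. At most $2w$ other indices contribute, and each contributes a bounded amount. All the $Q_i$ have the same degree, so the orbit contributes
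$$k\deg(Q_0)\,\tau_{Q_0}(a_{w+1})+O(1).$$

Thus $h(a_k)$ is bounded or grows at least linearly. Our assumption and (8) exclude the second possibility. So $\deg(f^k)$ is bounded. $\square$

## References

- [A] F. Ambro, *Shokurov's boundary property*, J. Differential Geom. 67 (2004).
- [B1] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).
- [B2] C. Birkar, *Boundedness of Fano type fibrations*, Ann. Sci. ÉNS 57 (2024); arXiv:2209.08797.
- [B3] C. Birkar, *Singularities on Fano fibrations and beyond*, arXiv:2305.18770.
- [BC] J. Blanc, S. Cantat, *Dynamical degrees of birational transformations of projective surfaces*, J. Amer. Math. Soc. 29 (2016).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BDJK] J. Bell, J. Diller, M. Jonsson, H. Krieger, *Birational maps with transcendental dynamical degree*, arXiv:2107.04113.
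- [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
- [BDS] C. Birkar, G. Di Cerbo, R. Svaldi, *Boundedness of elliptic Calabi–Yau varieties with a rational section*, J. Differential Geom. 128 (2024).
- [Br] M. Bridson, *On the semisimplicity of polyhedral isometries*, Proc. Amer. Math. Soc. 127 (1999).
- [C] S. Cantat, *Progress concerning groups of algebraic transformations*, lecture in Proc. ICM 2018; question numbered as cited in [H].
- [CX] S. Cantat, J. Xie, *On degrees of birational mappings*, arXiv:1802.08470.
- [DN] T.-C. Dinh, V.-A. Nguyên, *Comparison of dynamical degrees for semi-conjugate meromorphic maps*, Comment. Math. Helv. 86 (2011).
- [GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).
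- [GKKP] D. Greb, S. Kebekus, S. Kovács, T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS 114 (2011).
- [H] F. Hu, *Degree growth of rational and meromorphic self-maps*, arXiv:2610.18094.
- [K] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.
- [L] A. Lonjou, *Sur l'hyperbolicité de graphes associés au groupe de Cremona*, Épijournal Géom. Algébrique 3 (2019), Article 11.
- [LU] A. Lonjou, C. Urech, *Actions of Cremona groups on CAT(0) cube complexes*, arXiv:2001.00783.
- [N] N. Nakayama, *Zariski-decomposition and abundance*, MSJ Memoirs 14, 2004.
- [PS] Yu. Prokhorov, C. Shramov, *Jordan property for groups of birational selfmaps*, Compos. Math. 150 (2014).
- [X] J. Xie, *Algebraic dynamics and recursive inequalities*, arXiv:2402.12678.
- [Z] Q. Zhang, *Rational connectedness of log Q-Fano varieties*, J. Reine Angew. Math. 590 (2006).
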